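# Gamma conjecture II for Lagrangian and maximal orthogonal Grassmannians

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cheong computed the spectrum of quantum multiplication on LG(n) and OG(n) and deduced Conjecture O for these varieties. We prove Gamma conjecture II for both series, for all n. The proof builds a full exceptional collection from Hecke functors. It then shows that, through the Gamma class, these functors act as flat Clifford operators for the quantum connection.

## 1. Introduction

### 1.1. The conjecture

Let $X$ be a Fano manifold of dimension $D$ whose quantum cohomology $(H,\star)$ at $q=1$ is semisimple. Put $A=c_1\star$ and $\rho=c_1\cup$, and let $\mu$ act on $H^{2p}$ by $p-D/2$. A *flat section* is a solution of
$$z\partial_z y=(z^{-1}A-\mu)y$$
on the universal cover of $\mathbb C^*$. We use three facts from [GGI].

**(F1)** There is a unique fundamental solution $Y(z)=z^{-\mu}T(z)z^{\rho}$ with $T$ holomorphic on $\mathbb P^1\setminus\{0\}$ and $T(\infty)=1$.

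Let $\widehat\Gamma=\prod\Gamma(1+\beta)$, the product over the Chern roots $\beta$ of $TX$, and let $\mathrm{Ch}=\sum_p(2\pi i)^p\mathrm{ch}_p$. For $E\in D^b(X)$ put
$$\mathcal Z(E)=(2\pi)^{-D/2}\,Y(z)\bigl(\widehat\Gamma\,\mathrm{Ch}(E)\bigr).$$

**(F2)** The Poincaré pairing $[y,y'):=(y(e^{-\pi i}z),y'(z))$ of two flat sections is constant, and $[\mathcal Z(E),\mathcal Z(F))=\chi(E,F)$.

Let $\Psi_1,\dots,\Psi_s$ be the primitive idempotents, rescaled so that $(\Psi_a,\Psi_b)=\delta_{ab}$, and write $A\Psi_a=u_a\Psi_a$. A phase $\phi\in\mathbb R$ is *admissible* if $e^{i\phi}$ is parallel to no nonzero difference $u_a-u_b$.

**(F3)** [GGI, Prop. 2.5.1] For admissible $\phi$ there is a unique basis of flat sections $y_a$ such that $e^{u_a/z}y_a\to\Psi_a$ as $z\to0$ in a sector $|\arg z-\phi|<\pi/2+\varepsilon_0$, for some $\varepsilon_0>0$. The $u_a$ need not be distinct.

**Gamma conjecture II** [GGI, Conj. 4.6.1]. *Number the $u_a$ so that $\operatorname{Im}(e^{-i\phi}u_a)$ is weakly decreasing. Then there is a full exceptional collection $(F_1,\dots,F_s)$ in $D^b(X)$ with $y_a=\mathcal Z(F_a)$ for all $a$.*

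The conjecture can be stated at any semisimple point of big quantum cohomology, and its validity does not depend on the point [GGI, Rem. 4.6.3]. It implies the parts of Dubrovin's conjecture on Stokes and central connection matrices [GGI, §4.6].

### 1.2. Previous results

Let $LG(n)=LG(n,2n)$ and $OG(n)=OG(n,2n+1)$. Their quantum cohomology at $q=1$ is semisimple [CMP]. Cheong [Ch] diagonalized it and proved Conjecture O for them. Conjecture O holds for all $G/P$ by Cheong–Li [CL], and so does Gamma conjecture I by Chow [Cho]. These two conjectures concern only the eigenvalues of maximal modulus and the single flat section $\mathcal Z(\mathcal O)$.

Kuznetsov–Polishchuk [KP] constructed exceptional collections of maximal length on isotropic Grassmannians, and Fonarev [Fo] proved them full on $LG(n)$. Samokhin–van der Kallen [SK] constructed full exceptional collections on every $G/P$. Li–Liu–Yu–Zhang [LLYZ] proved that the big quantum cohomology of $G/P$ is convergent and generically semisimple. This settles the qualitative part of Dubrovin's conjecture for $G/P$, but does not relate any collection to the basis $y_a$.

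Gamma conjecture II has been proved for:

- type A Grassmannians [GGI];
- toric Fano manifolds [FZ];
- quadrics [HK] (see also [Sh] for $LG(2)$);
- del Pezzo surfaces [HKLS1];
- Milnor hypersurfaces [HKLS2];
- a quadric projective bundle [Li].

To my knowledge, the only known cases in our two series are $LG(n)$ with $n\le2$ and $OG(n)$ with $n\le3$. These are projective spaces or quadrics.

### 1.3. New results

**Theorem A.** *Gamma conjecture II holds for $LG(n)$ and $OG(n)$, for every $n$ and every admissible phase.*

Both varieties are $\mathbb P^1$ for $n=1$, so we assume $n\ge2$. We view $X$ as a variety of $N$-dimensional isotropic subspaces $U$ in a $2N$-dimensional space $V$.

| Case | $X$ | $N$ | $\epsilon$ | $M=N+\epsilon$ |
|---|---|---|---|---|
| (LG) | $LG(n,2n)$ | $n$ | $1$ | $n+1$ |
| (OG) | one component of $OG(n+1,2n+2)$ | $n+1$ | $-1$ | $n$ |

Put $\delta=\det U^*$, so that $\omega_X=\delta^{-M}$. For $k\in\mathbb Z$ put
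$$\kappa=\kappa(k)=k+\tfrac{M+1}2,\qquad v_k=2M\cdot4^{-\epsilon/(2M)}e^{-\pi i\kappa/M}.$$
The Hecke functors $\Phi_k$ and the half-integer twists in the next theorem are defined in §3.

**Theorem B.** *Let $J=\{-N,\dots,M-N-1\}$. Let $I=\{k_1>\dots>k_r\}$ run over all subsets of $J$ in case (OG), and over those with $r\equiv N \pmod 2$ in case (LG). Put*
$$E_I=\Phi_{k_1}\cdots\Phi_{k_r}(\delta^{-N/2}),\qquad u_I=\tfrac12\sum_{k\in I}v_k-\tfrac12\sum_{k\in J\setminus I}v_k .$$

1. *The $E_I$, ordered by $\sum_{k\in I}2^k$, form a full exceptional collection in $D^b(X)$.*
2. *As $z\to0$ on any ray with $|\arg z+\epsilon\pi/M|<\pi/(2M)$, the vector $e^{u_I/z}\mathcal Z(E_I)$ tends to a nonzero multiple of a primitive idempotent with eigenvalue $u_I$. Each primitive idempotent occurs exactly once.*

The collections in Theorem A come from the $E_I$ by the explicit mutations and twists of §2.

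**Corollary C.** *Gamma conjecture II holds for every compact Hermitian symmetric space of classical type, that is, every product of Grassmannians, quadrics, and varieties $LG(n)$ and $OG(n)$.*

The two exceptional Hermitian symmetric spaces are not treated here.

**Sources of ideas.** The strategy is a spinor analogue of the exterior power argument in [GGI]. Golyshev–Manivel [GM] found the relation between quantum multiplication on $OG(n)$ and the half-spin representation. The operators of §4 are a version of the vertex operators for Schur $Q$-functions [Ji]. In type A, correspondences were used to build semiorthogonal decompositions in [Hs] and were linked to Clifford algebras in [JLZ]. Our generators resemble the blocks of [KP], and we prove fullness through stability under a twist, as in [Fo].

## 2. A criterion using one ray

**Lemma 2.1.** *Let $\phi$ be admissible. Let $E_1,\dots,E_s$ be the members of a full exceptional collection, listed in any order. Suppose that each $e^{u_a/z}\mathcal Z(E_a)$ tends to a nonzero multiple of $\Psi_a$ as $z\to0$ on the ray $\arg z=\phi+\pi/2$. Then Gamma conjecture II holds for every admissible phase.*

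*Proof.* Renumber so that $\operatorname{Im}(e^{-i\phi}u_a)$ is weakly decreasing. On the ray, $\operatorname{Re}(u_a/z)=\operatorname{Im}(e^{-i\phi}u_a)/|z|$. So for $b>a$, either $u_b=u_a$ or $y_b$ is exponentially larger than $y_a$. Since the $\Psi_b$ are independent, the hypothesis forces $\mathcal Z(E_a)\in\operatorname{span}(y_1,\dots,y_a)$, with nonzero coefficient of $y_a$.

In the given exceptional collection, move $E_s$ to the last place by right mutations. This does not change the other members. Then move $E_{s-1}$ to place $s-1$, and so on. The result is a full exceptional collection $(F_1,\dots,F_s)$ with $\langle F_1,\dots,F_a\rangle=\langle E_1,\dots,E_a\rangle$ for all $a$. Hence the bases $(\mathcal Z(F_a))$ and $(y_a)$ define the same flag.

On the ray, (F3) gives $[y_a,y_b)=e^{(u_a-u_b)/z}(\delta_{ab}+o(1))$. Thus $[y_a,y_a)=1$, and $[y_a,y_b)=0$ for $a>b$. By (F2), the $\mathcal Z(F_a)$ satisfy the same relations. A basis with these relations is determined up to signs by its flag. After shifting the $F_a$ we get $y_a=\mathcal Z(F_a)$.

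The $F_a$ now satisfy the hypothesis for every admissible $\phi'\in[\phi-\pi,\phi]$. Iterating gives all admissible $\phi'\le\phi$. Finally, (F1) gives $\mathcal Z(E)(e^{2\pi i}z)=\pm\mathcal Z(E\otimes\omega_X^{-1})(z)$, so the statement is invariant under $\phi\mapsto\phi+2\pi$. ∎

## 3. Hecke functors and an exceptional collection

All functors are derived, and $\langle\cdots\rangle$ denotes the generated triangulated subcategory.

### 3.1. The functors

In case (OG), $\delta$ has a square root $\delta^{1/2}$. We put $\mathcal D=\mathcal D^\circ=D^b(X)$.

In case (LG), we adjoin a square root formally. Put $\mathcal D=\mathcal D_0\oplus\mathcal D_1$, where $\mathcal D_0=D^b(X)$ and $\mathcal D_1$ is a second copy whose objects are written $E\otimes\delta^{1/2}$. Then $E\otimes\delta^{r/2}\in\mathcal D_r$, with indices taken mod 2. Put $\mathcal D^\circ=\mathcal D_N$.

Let $Z$ be the variety of triples $(U,W,U')$, where $U\in X$, $U'$ is maximal isotropic, and $W\subset U\cap U'$ has dimension $N-1$. In case (OG) we require $U'$ to lie in the other component, which we identify with $X$ by a fixed reflection. The projections $p,p':Z\to X$ are smooth of relative dimension $n$, and an involution of $Z$ exchanges them. Put $L=(U/W)^*$ and $L'=(U'/W)^*$. Then
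$$p^*\delta\otimes L^{-1}=\det W^*=p'^*\delta\otimes L'^{-1}.\tag{1}$$

Let $\varpi:P=\{W\subset U\}\to X$ be the bundle of hyperplanes in $U$. The line bundle $L$ is its relative $\mathcal O(-1)$.

- In case (OG), $Z=P$ and $L'=L^{-1}$.
- In case (LG), $Z=\mathbb P(W^\perp/W)\to P$ is a $\mathbb P^1$-bundle with relative $\mathcal O(1)$ equal to $L'$. The divisor $\{U=U'\}\cong P$ is the zero locus of the section of $LL'$ given by the symplectic form.

In both cases $\omega_p=p'^*\delta^{-1}\otimes L^{N-1}L'^{-\epsilon}$.

Define $\Phi_k:\mathcal D\to\mathcal D$ by
$$\Phi_k(E\otimes\delta^{r/2})=\delta^{(r-1)/2}\otimes p_*(L^aL'^b\otimes p'^*E),\qquad E\in D^b(X),\tag{2}$$
where
$$a-b=M+1+k-r,\qquad -1\le a+b\le N-1.$$

**Lemma 3.1.** *Up to isomorphism, $\Phi_k$ is independent of the choices in (2). We have $\Phi_{k+1}(E\otimes\delta^{1/2})\cong\Phi_k(E)\otimes\delta^{1/2}$. The right adjoint of $\Phi_k$ is $\Phi_{k-M}[n]$.*

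*Proof.* Independence of $r$ follows from (1); in case (OG) we take its square root, using that $\operatorname{Pic}Z$ is torsion-free. In case (OG), only $a-b$ matters. In case (LG), the cokernel of $L^{a-1}L'^{b-1}\to L^aL'^b$ is $L^{a+b}$ on $\{U=U'\}$. It contributes nothing when $1\le a+b\le N-1$, because then $\varpi_*L^{a+b}=0$.

The second claim is immediate from (2).

By Grothendieck duality, the right adjoint sends $F\otimes\delta^{(r-1)/2}$ to
$$\delta^{(r-2)/2}\otimes p'_*(L'^{a'}L^{b'}\otimes p^*F)[n],\qquad a'=-b-\epsilon,\quad b'=N-1-a.$$
Here $a'-b'=M+1+(k-M)-(r-1)$. In case (LG), $a'+b'=N-2-(a+b)$ again lies in $[-1,N-1]$. ∎

### 3.2. The action on Schur functors

A *generator* is an object
$$S(r,\lambda)=\Sigma^\lambda U^*\otimes\delta^{r/2},$$
where $r\ge0$ and $\lambda$ is a partition with $\ell(\lambda)\le\min(r,N)$ rows. Its *level* is $\mathrm{lv}=r+\lambda_1$. Let $\mathcal A_m\subset\mathcal D$ be generated by the generators of level at most $m$. Thus $\mathcal A_0=\langle\mathcal O\rangle$.

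Every generator has endomorphism ring $\mathbb C$. Indeed, its endomorphism bundle is a sum of bundles $\Sigma^\alpha U^*$ with $\sum\alpha_j=0$. Such a weight is dominant for $Sp_{2N}$ or $SO_{2N}$ only if $\alpha=0$, and this summand occurs once.

Fix a generator $S(r,\lambda)$ and an integer $k$, and put $c=k-r$. In case (LG), choose $d\in\{-N-1,-N\}$ with $d\equiv c\pmod2$, and take $a+b=N+d$ in (2).

By the branching rule, $\Sigma^\lambda U'^*$ is filtered by the bundles $\Sigma^\nu W^*\otimes L'^t$, where
$$\lambda_1\ge\nu_1\ge\lambda_2\ge\dots\ge\nu_{N-1}\ge\lambda_N,\qquad t=|\lambda|-|\nu|.$$
We have $0\le t\le\lambda_1$, with $t=\lambda_1$ exactly when $\nu=\bar\lambda:=(\lambda_2,\lambda_3,\dots)$.

In case (LG), the direct image of $L'^j$ on $P$ is $\operatorname{Sym}^j(W^\perp/W)$ for $j\ge0$, zero for $j=-1$, and $\operatorname{Sym}^{-j-2}(W^\perp/W)[-1]$ for $j\le-2$. Moreover, $W^\perp/W$ is an extension of $L$ by $L^{-1}$.

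It follows that $\Phi_kS(r,\lambda)$ is an iterated extension of the *terms*
$$C(h,\nu)=\delta^{(r-1)/2}\otimes\varpi_*(\Sigma^\nu W^*\otimes L^{N+h}).$$
There is one term for each $\nu$ and each integer $h$ satisfying the following condition.

- Case (OG): $h=c-t$.
- Case (LG): $h\equiv c-t \pmod 2$ and $\min(c-t,d+t)<h\le\max(c-t,d+t)$. The term carries an extra shift $[-1]$ when $c-t>d+t$.

Bott's theorem for $GL_N$, applied to the weight $(\nu,N+h)$, computes the terms.

- **(B1)** If $h=-N$, then $C(h,\nu)=\Sigma^\nu U^*\otimes\delta^{(r-1)/2}$.
- **(B2)** If $-N<h<-\ell(\nu)$, then $C(h,\nu)=0$.
- **(B3)** Let $h\ge-\ell(\nu)$. If $\alpha=(\nu_1-1,\dots,\nu_j-1,h+j,\nu_{j+1},\dots)$ is a partition for some $0\le j\le\ell(\nu)$, then $C(h,\nu)$ is a shift of the generator $S(r+1,\alpha)$. Otherwise it is zero. Here $|\alpha|=h+|\nu|$ and $\alpha_1=\max(h,\nu_1-1)$. When $h\ge\nu_1$, the shift is $[1-N]$.

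We record two consequences of the range of $h$.

- **(C1)** We have $c-t\ge k-\mathrm{lv}$, with equality exactly for $\nu=\bar\lambda$. If $c-t\ge-M$, then $h>-N$. If $c-t=-M-1$, then $h\ge-N$, and the value $h=-N$ occurs, with no extra shift.
- **(C2)** Either $h\le c-t$, or we are in case (LG) and $h\le d+t<\lambda_1$. Call $(h,\nu)=(c,\lambda)$ the *leading term*; it occurs if $\ell(\lambda)<N$ and $c\ge-1$. A nonzero term of type (B3) has level at most $\max(\mathrm{lv},k+1)$ if it is leading, and at most $\max(\mathrm{lv},k)$ otherwise.

**Lemma 3.2.** *Let $0\le k<M$.*

1. *$\Phi_k\mathcal A_M\subset\mathcal A_M$.*
2. *If $S(r,\lambda)$ has level at most $k$, then one term of $\Phi_kS(r,\lambda)$ is $S(r+1,(k-r,\lambda))[-n]$, and the others lie in $\mathcal A_k$. Consequently $\mathcal A_k$ and $\Phi_k\mathcal A_k$ generate $\mathcal A_{k+1}$.*
3. *Let $S(r,\lambda)$ have level at most $k+1$. If $k=M-1$, assume that it lies in $\mathcal D^\circ$. Then $\Phi_{k-M}S(r,\lambda)$ is $S(r-1,\bar\lambda)$ if the level is $k+1$, and is zero otherwise.*

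*Proof.* In (1) and (2), every term has $h>-N$ by (C1). So (1) follows from (C2).

In (2), we have $c\ge\lambda_1$. Also $\ell(\lambda)<N$, because the level is at most $N$. So the leading term occurs and has the stated form, and (C2) places the other terms in $\mathcal A_k$. Every generator of level $k+1$ arises as such a leading term.

In (3), we have $c=k-M-r<-r$. We claim that every term has $h<-\ell(\nu)$. This is clear if $h\le c-t$. Otherwise we are in case (LG) and $h\le d+t$.

In that case $d\le-k-1$. This is automatic for $k<N$. For $k=N$, the assumption $r\equiv N$ gives $c\equiv N+1$, so $d=-N-1$. Since $t\le\lambda_1\le k+1-r$, we get $h\le-r$. Equality forces level $k+1$ and $\nu=\bar\lambda$, and then $\ell(\nu)<r$. This proves the claim.

By (B2), only terms with $h\le-N$ survive. Apply (C1) with $k-M$ in place of $k$. Such a term exists exactly when the level is $k+1$, and it is then unique and equal to $C(-N,\bar\lambda)$. Now use (B1). ∎

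**Lemma 3.3.** $\mathcal A_{M+1}=\mathcal A_M$.

*Proof.* Let $S(j,\alpha)$ be a generator of level $M+1$. We show that it lies in $\mathcal A_M$ by induction on $j$, and for fixed $j$ on $|\alpha|$.

If $j=1$, the generator is $\operatorname{Sym}^MU^*\otimes\delta^{1/2}$. Consider the exact Koszul complexes
$$0\to\Lambda^mU\to\Lambda^mV\otimes\mathcal O\to\Lambda^{m-1}V\otimes U^*\to\dots\to\operatorname{Sym}^mU^*\to0.$$
They show that $\Lambda^mU\otimes\delta^{1/2}\in\mathcal A_M$ for $m<M$, and that it suffices to prove the same for $m=M$. In case (LG), $\Lambda^MU=0$. In case (OG), the trivial bundle attached to one of the half-spin representations is filtered by the bundles $\Lambda^mU\otimes\delta^{1/2}$ with $m\le M$ and $m\equiv M\pmod 2$, each occurring once. Since $\mathcal O\in\mathcal A_M$, the claim follows.

If $j\ge2$, put
$$\lambda=(\alpha_1+1,\alpha_3,\alpha_4,\dots),\qquad k=\alpha_2+j-2\in[0,M-1].$$
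The generator $S(j-1,\lambda)$ has level $M+1$, so it lies in $\mathcal A_M$ by induction. By Lemma 3.2(1), so does $\Phi_kS(j-1,\lambda)$. Here $c=\alpha_2-1\ge-1$ and $\ell(\lambda)<N$, so the leading term occurs. By (B3) it is a shift of $S(j,\alpha)$.

Every other nonzero term of type (B3) is a shift of some $S(j,\alpha')$ of level at most $M+1$. It satisfies $|\alpha'|<|\alpha|$, because $h-t<c$ by (C2) and $d<c$. So it lies in $\mathcal A_M$.

By (C1), a term with $h\le-N$ requires $k=0$ and $\nu=\bar\lambda$. Then $j=2$, and the term is $\mathcal O$.

All terms other than the leading one therefore lie in $\mathcal A_M$, and so the leading one does too. ∎

For $I=\{k_1>\dots>k_r\}$, write $\Phi_I=\Phi_{k_1}\cdots\Phi_{k_r}$.

**Proposition 3.4.** *The objects $\Phi_I\mathcal O$ with $I\subset\{0,\dots,M-1\}$ generate $\mathcal D$. Those lying in $\mathcal D^\circ$, ordered by $\sum_{k\in I}2^k$, form a full exceptional collection in $\mathcal D^\circ$.*

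*Proof.* Let $0\le k<M-1$, and let $S$ be a generator of level at most $k$. Write $\Phi_k^R$ for the right adjoint. Lemmas 3.1 and 3.2 give
$$\Phi_k^RS=0,\qquad \Phi_k^R\Phi_kS\cong S.$$
In particular $\Phi_kS\neq0$, so the adjunction unit $S\to\Phi_k^R\Phi_kS$ is nonzero. Since $\operatorname{End}S=\mathbb C$, the unit is an isomorphism.

Hence $\Phi_k$ is fully faithful on $\mathcal A_k$, and $\mathcal A_{k+1}=\langle\mathcal A_k,\Phi_k\mathcal A_k\rangle$ is a semiorthogonal decomposition. For $k=M-1$, the same argument applies to the part of this decomposition lying in $\mathcal D^\circ$. By induction, the $\Phi_I\mathcal O$ generate $\mathcal A_M$, and those in $\mathcal D^\circ$ form an exceptional collection generating $\mathcal A_M\cap\mathcal D^\circ$.

By Lemma 3.3, $\mathcal A_M\otimes\delta^{1/2}\subset\mathcal A_{M+1}=\mathcal A_M$. So $\mathcal A_M$ contains $\delta^{r/2}$ for all $r\ge0$. Since $\delta$ is ample, the admissible subcategory $\mathcal A_M\cap\mathcal D^\circ$ has zero orthogonal, and so it equals $\mathcal D^\circ$. Twisting once more by $\delta^{1/2}$ gives $\mathcal A_M=\mathcal D$. ∎

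Twisting by $\delta^{-N/2}$ and using Lemma 3.1 proves Theorem B(1).

## 4. Clifford operators on quantum cohomology

Let $G=Sp_{2n}$ in case (LG). In case (OG), let $G=Spin_{2n+1}$ be the stabilizer of the vector defining our reflection. Then
$$\mathcal H=H_G^*(X;\mathbb C)=\mathbb C[x_1,\dots,x_n]^{S_n}$$
is free of rank $2^n$ over $R=\mathbb C[x_1^2,\dots,x_n^2]^{S_n}$, and $H=\mathcal H/R_+\mathcal H$. Put $x_0=0$. The Chern roots of $U^*$ are $x_1,\dots,x_n$ in case (LG), and $x_0,\dots,x_n$ in case (OG). In both cases $c_1=M\sigma$, where $\sigma=\sum x_j$.

For $g\in\mathcal H$, let $g^{(j)}$ be the result of substituting $-x_j$ for $x_j$; in particular $g^{(0)}=g$. For $f\in R[u]$ define
$$\psi_fg=\sum_{j=0}^n\frac{f(x_j)\,g^{(j)}}{\prod_{0\le l\le n,\ l\ne j}(x_l-x_j)},\qquad \psi_m:=\psi_{u^m}.\tag{3}$$
Writing $g$ in terms of power sums shows that $g^{(j)}=\tilde g(x_j)$ for a polynomial $\tilde g\in\mathcal H[u]$ independent of $j$. Recall Lagrange's identity
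$$\sum_j \frac{x_j^m}{\prod_{l\ne j}(x_l-x_j)}=(-1)^n\,\mathrm h_{m-n}(x),$$
where $\mathrm h$ denotes the complete symmetric polynomials. It shows that $\psi_f$ is an $R$-linear endomorphism of $\mathcal H$, and that $\psi_m$ has degree $m-n$. The definition extends to power series after completion. The operator induced on $H$ depends only on $f$ modulo $R_+$ and $u^{2n+1}$.

Directly from (3),
$$[\sigma,\psi_f]=2\psi_{uf},\qquad \psi_f=0\ \text{ for } f=u\prod_{l=1}^n(u^2-x_l^2).\tag{4}$$
In the double sum for $\psi_f\psi_{f'}g$, the term with indices $j\ne l$ is
$$\frac{f(x_j)f'(x_l)\,g^{(j)(l)}}{(x_j^2-x_l^2)\prod_{m\ne j,l}(x_m-x_j)(x_m-x_l)}.\tag{5}$$
These terms cancel in the anticommutator, leaving
$$\{\psi_f,\psi_{f'}\}=\sum_{j=0}^n\frac{f(x_j)f'(-x_j)+f(-x_j)f'(x_j)}{\prod_{l\ne j}(x_l^2-x_j^2)}\in R.\tag{6}$$
On $H$ this says that $\{\psi_a,\psi_b\}=2(-1)^{n+a}$ if $a+b=2n$, and that it is zero otherwise.

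**Lemma 4.1.** *In equivariant quantum cohomology,*
$$\frac{c_1\star}{2M}=\frac\sigma2+\frac q4\,\psi_0\quad\text{(LG)},\qquad\qquad \frac{c_1\star}{2M}=\frac\sigma2-q\,\psi_1\psi_0\quad\text{(OG)}.$$

*Proof.* The ample generator of $\operatorname{Pic}X$ has class $\sigma$ in case (LG) and $\sigma/2$ in case (OG). Quantum multiplication by it involves only $q^0$ and $q^1$ [KT1, KT2]. The same holds equivariantly, because the quantum terms of the equivariant Chevalley formula are the non-equivariant ones [Mi].

By the divisor axiom, the coefficient of $q$ is $\Theta=\mathrm{ev}_{1*}\mathrm{ev}_2^*$, computed on the space of lines with two marked points. Lines are parametrized by isotropic subspaces of dimension $N-1$ in case (LG) and $N-2$ in case (OG). Localization along the fibres of $\mathrm{ev}_1$ gives, respectively,
$$\Theta g=\sum_{j=1}^n\frac{g-g^{(j)}}{2x_j\prod_{l\ne 0,j}(x_l-x_j)},\qquad 
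\Theta g=\sum_{0\le j<l\le n}\frac{g-g^{(j)(l)}}{(x_j+x_l)\prod_{m\ne j,l}(x_m-x_j)(x_m-x_l)}.$$
Compare these with (3) and (5). The operator $\Theta-\frac12\psi_0$ in the first case, and $\Theta+\psi_1\psi_0$ in the second, is multiplication by a rational function. It kills $1$ for degree reasons, so it is zero. ∎

We now define a cohomological counterpart $\mathbb H$ of $\mathcal D$.

- In case (OG), let $\mathbb H=H$ with $q=1$, and put $\iota=\mathrm{id}$.
- In case (LG), let $\mathbb H=H_0\oplus H_1$, where $H_r$ is $H$ with the quantum product at $q=(-1)^r$. Let $\iota$ exchange the two copies, regard $q$ as an operator, and put $\eta=q\iota$. The map $\mathrm{Ch}$ sends $\mathcal D_r$ to $H_r$, with $\mathrm{Ch}(\delta^{1/2})=e^{\pi i\sigma}$.

In both cases $\mathbb H$ is a semisimple algebra of dimension $2^M$, since rescaling by the grading identifies the rings at $q=\pm1$. Facts (F1) and (F3) hold on each summand. We define $A,\mu,\rho,Y$ and $\mathcal Z$ summand by summand. *From now on, terms containing $\eta$ are omitted in case (OG).*

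Put $\mathsf e_j=\iota\psi_j$, and let
$$\mathbb V=\operatorname{span}(\mathsf e_0,\dots,\mathsf e_{2n},\eta)\subset\operatorname{End}\mathbb H.$$
We have $\eta^2=-1$ and $\{\eta,\mathsf e_j\}=0$. Together with (6), this shows that the listed operators form a basis of $\mathbb V$, and that the anticommutator is a nondegenerate scalar-valued form on $\mathbb V$.

Put $B=A/(2M)$ and $\varsigma=(-1)^{M-1}$. By (4), (6) and Lemma 4.1, we have $[B,\mathsf e_j]=\mathsf e_{j+1}$ except as listed here:
$$\begin{aligned}
&\text{(LG)}&&[B,\mathsf e_{2n}]=\tfrac\varsigma2\eta,&&[B,\eta]=\tfrac12\mathsf e_0;\\
&\text{(OG)}&&[B,\mathsf e_{2n-1}]=\mathsf e_{2n}+2\varsigma\mathsf e_0,&&[B,\mathsf e_{2n}]=2\varsigma\mathsf e_1.
\end{aligned}\tag{7}$$
Also $[\mu,\mathsf e_j]=(j-n)\mathsf e_j$ and $[\mu,\eta]=0$.

## 5. Hecke functors act as flat Clifford operators

Fix $k\in\mathbb Z$, recall that $\kappa=k+(M+1)/2$, and put
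$$\gamma(u)=\Gamma(1+u)^{2N}\,\Gamma(1+2u)^{\epsilon},\qquad K_k=\iota\,\psi_{\gamma(u)e^{2\pi i\kappa u}}+\pi^ne^{-\pi i\kappa}\eta\in\mathbb V.$$

**Lemma 5.1.** *For $E\in\mathcal D$,*
$$K_k\bigl(\widehat\Gamma\,\mathrm{Ch}(E)\bigr)=C_X\,\widehat\Gamma\,\mathrm{Ch}(\Phi_kE),$$
*where $C_X=2(2\pi i)^n$ in case (LG) and $C_X=(2\pi i)^n$ in case (OG).*

*Proof.* We may assume $E=E'\otimes\delta^{r/2}$ with $E'$ an equivariant bundle, and compute equivariantly. In this proof, $j$ and $l$ index the $N$ Chern roots of $U^*$. Put
$$g=\mathrm{Ch}(E),\qquad y_j=e^{2\pi ix_j},\qquad \operatorname{sh}(x)=e^{\pi ix}-e^{-\pi ix}.$$

Apply the localization formula in K-theory to (2). The fixed point $L=y_j$ in the fibre of $P\to X$ contributes the denominator
$$\prod_{l\ne j}(1-y_j/y_l)=y_j^{N/2}e^{-\pi i\sigma}\prod_{l\ne j}\operatorname{sh}(x_l-x_j).$$
In case (LG), two fixed points $L'=y_j^{\mp1}$ lie above it, with further denominators $1-y_j^{\pm2}$. Therefore
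$$\mathrm{Ch}(\Phi_kE)=\sum_j\frac{y_j^\kappa\,g^{(j)}}{b_j\prod_{l\ne j}\operatorname{sh}(x_l-x_j)}+\Omega g.\tag{8}$$
In case (OG), $b_j=1$ and $\Omega=0$. In case (LG), $b_j=\operatorname{sh}(-2x_j)$ and
$$\Omega=e^{-\pi i\sigma}\sum_j\frac{y_j^{a+b}}{(1-y_j^{-2})\prod_{l\ne j}(1-y_j/y_l)}
=\frac1{2\prod_l\operatorname{sh}(x_l)}+\frac{(-1)^{a+b}}{2\prod_l2\cos\pi x_l}.\tag{9}$$
The last equality is the residue theorem for the form
$$\frac{w^{a+b}}{(1-w^{-2})\prod_l(1-w/y_l)}\,\frac{dw}w .$$
Its only poles are at the $y_l$ and at $\pm1$, because $-1\le a+b\le N-1$.

To compute the left side of the lemma, lift $\gamma(u)e^{2\pi i\kappa u}$ to
$$f(u)=e^{2\pi i\kappa u}\,\Gamma(1+2u)^\epsilon\prod_l\Gamma(1+u-x_l)\Gamma(1+u+x_l),$$
whose coefficients lie in the completion of $R$. We have $\widehat\Gamma=\prod\Gamma(1+x_j+x_l)$, taken over $j\le l$ in case (LG) and over $j<l$ in case (OG). The identity $\Gamma(1+x)\Gamma(1-x)=2\pi ix/\operatorname{sh}(x)$ gives
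$$f(x_j)\frac{\widehat\Gamma^{(j)}}{\widehat\Gamma}=y_j^\kappa\prod_{l\ne j}\frac{2\pi i(x_l-x_j)}{\operatorname{sh}(x_l-x_j)}\times\begin{cases}4\pi ix_j/\operatorname{sh}(2x_j)&\text{(LG)},\\1&\text{(OG)}.\end{cases}$$
So the terms of $\widehat\Gamma^{-1}\psi_f(\widehat\Gamma g)$ indexed by Chern roots add up to $C_X$ times the sum in (8). This finishes case (OG).

In case (LG), formula (3) has one more term, indexed by $x_0$. It equals $(2\pi i)^ng/\prod_l\operatorname{sh}(x_l)$, which is $C_Xg$ times the first summand on the right of (9).

Modulo $R_+$, the second summand times $C_X$ is $(\pi i)^n(-1)^{n+k+r}$, since $a+b\equiv n+k+r\pmod 2$. On $H_r$, the operator $\pi^ne^{-\pi i\kappa}\eta$ equals $\iota$ times
$$\pi^n(-1)^{k+1}(-i)^n(-1)^{r+1},$$
which is the same number. ∎

**Lemma 5.2.** *The function $\Xi_k(z)=Y(z)K_kY(z)^{-1}$ takes values in $\mathbb V$. As $z\to0$ on any ray with $|\arg z+\pi\kappa/M|<\pi/2$, we have*
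$$e^{v_k/z}\,\Xi_k(z)\to\xi_k,$$
*where $\xi_k\in\mathbb V$ is nonzero and $[A,\xi_k]=v_k\xi_k$.*

*Proof.* We construct a $\mathbb V$-valued solution $\Xi$ of
$$z\partial_z\Xi=[z^{-1}A-\mu,\Xi].\tag{10}$$
For any such solution, $Y^{-1}\Xi Y$ is constant. We will identify the constant at $z=\infty$ and then study $z\to0$.

*The solution.* Put $t=z^{2M}$ and $\vartheta=t\partial_t$. Write
$$z^\mu\,\Xi\, z^{-\mu}=\sum_{j=0}^{2n}\varphi_j\mathsf e_j+\varphi_\eta\eta.$$
By (7), equation (10) becomes
$$\begin{aligned}
&\text{(LG)}&&\vartheta\varphi_j=\varphi_{j-1}\ (j\ge1),&&\vartheta\varphi_0=\tfrac12t^{-1/2}\varphi_\eta,&&\vartheta\varphi_\eta=\tfrac\varsigma2t^{-1/2}\varphi_{2n};\\
&\text{(OG)}&&\vartheta\varphi_j=\varphi_{j-1}\ (j\ge2),&&\vartheta\varphi_1=\varphi_0+2\varsigma t^{-1}\varphi_{2n},&&\vartheta\varphi_0=2\varsigma t^{-1}\varphi_{2n-1}.
\end{aligned}$$
Define
$$\varphi=\frac1{2\pi i}\int_{1-i\infty}^{1+i\infty}\frac{\gamma(s)}{s^{2n+1}}\,e^{2\pi i\kappa s}\,t^s\,ds.$$
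By Stirling's formula, $\gamma(s)$ decays like $e^{-\pi M|\operatorname{Im}s|}$ up to powers. So the integral converges in the stated sector.

We have $e^{2\pi i\kappa}=\varsigma$ and $\gamma(s+1)=(s+1)^{2n+1}(4s+2)^\epsilon\gamma(s)$. Shifting the contour by 1 gives
$$(4\vartheta+2)\vartheta^{2n+1}\varphi=\varsigma t^{-1}\varphi\quad\text{(LG)},\qquad \vartheta^{2n+1}\varphi=\varsigma t^{-1}(4\vartheta-2)\varphi\quad\text{(OG)}.$$
The systems are therefore solved as follows.

- Case (LG): $\varphi_j=\vartheta^{2n-j}\varphi$ for $j\geq 0$, and $\varphi_\eta=2t^{1/2}\vartheta^{2n+1}\varphi$.
- Case (OG): $\varphi_j=\vartheta^{2n-j}\varphi$ for $j\ge1$, and $\varphi_0=\vartheta^{2n}\varphi-2\varsigma t^{-1}\varphi$.

*Behaviour as $z\to\infty$.* Move the contour to $\operatorname{Re}s=-3/4$. The pole at $0$ contributes to $\varphi_j$ the coefficient of $u^j$ in $\gamma(u)e^{2\pi i\kappa u}t^u$, and contributes nothing to $\varphi_\eta$. In case (LG), $\gamma$ also has a simple pole at $-1/2$ with residue $\pi^n/2$. It contributes $\pi^ne^{-\pi i\kappa}$ to $\varphi_\eta$. All other contributions are $O(|t|^{-1/4})$.

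By (4), $z^\rho\psi_fz^{-\rho}=\psi_{t^uf}$, and $\rho$ commutes with $\eta$. Hence
$$z^\mu\,\Xi\,z^{-\mu}=z^\rho K_kz^{-\rho}+O(|t|^{-1/4}).$$
Now $T(z)=1+O(1/z)$, and $z^{\pm\rho}$ are polynomials in $\log z$. So $Y^{-1}\Xi Y\to K_k$, and therefore $\Xi=\Xi_k$.

*Behaviour as $z\to0$.* Put $w=4^{-\epsilon}e^{-2\pi i\kappa}t^{-1}$, so that $2Mw^{1/(2M)}=v_k/z$. By the duplication formula, $\varphi$ is a nonzero multiple of a Meijer function:
$$G^{2n+2,0}_{0,2n+2}\bigl(w\mid 0,\dots,0,\tfrac12\bigr)\quad\text{(LG)},\qquad G^{2n+1,0}_{1,2n+1}\Bigl(w\Bigm|{\textstyle{1/2\atop0,\dots,0}}\Bigr)\quad\text{(OG)}.$$
We use Barnes' expansion [Lu, §5.7]. For $\beta=m-l\ge2$ and $w\to\infty$ with $|\arg w|<\beta\pi$,
$$G^{m,0}_{l,m}\Bigl(w\Bigm|{\textstyle{a_1,\dots,a_l\atop b_1,\dots,b_m}}\Bigr)\sim e^{-\beta w^{1/\beta}}\,w^{\left(\frac{1-\beta}2+\sum b_j-\sum a_j\right)/\beta}\sum_{j\ge0}C_jw^{-j/\beta},\qquad C_0\ne0.$$
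In both of our cases $\beta=2M$, and the power of $w$ is $-n/(2M)$. Thus
$$\varphi\sim e^{-v_k/z}z^n(C_0'+C_1'z+\cdots),\qquad C_0'\ne0.$$
This expansion holds in an open sector, so it can be differentiated termwise.

Since $\Xi=\sum_j z^{n-j}\varphi_j\mathsf e_j+\varphi_\eta\eta$, the function $e^{v_k/z}\Xi$ has an asymptotic power series in $z$. Its constant term $\xi_k$ has $\mathsf e_{2n}$-coefficient $C_0'\neq0$. The leading order of (10) gives $[A,\xi_k]=v_k\xi_k$. ∎

Lemma 5.1 and the definition of $\Xi_k$ give
$$\mathcal Z(\Phi_kE)=C_X^{-1}\,\Xi_k(z)\,\mathcal Z(E).\tag{11}$$

The numbers $v_k$ take $2M$ distinct values, and $v_{k-M}=-v_k$. The operator $\operatorname{ad}A$ is skew for the anticommutator form on $\mathbb V$, and $\dim\mathbb V$ is $2M$ in case (LG) and $2M+1$ in case (OG). So its eigenvalues on $\mathbb V$ are simple: they are the $v_k$, together with $0$ in case (OG). By nondegeneracy,
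$$\{\xi_k,\xi_l\}\ne0\iff k-l\equiv M\pmod{2M}.\tag{12}$$

The operator $A$ can have repeated eigenvalues, so its eigenvectors need not be multiples of idempotents. The next lemma deals with this.

**Lemma 5.3.** *Each $\xi_k$ maps every primitive idempotent of $\mathbb H$ to a multiple, possibly zero, of a primitive idempotent.*

*Proof.* Specializing the equivariant theory at $\mathbf a\in\operatorname{Spec}R$ gives an algebra $\mathbb H_{\mathbf a}$ and an operator $A_{\mathbf a}$. For $\mathbf a$ near $0$, the algebra is semisimple and its primitive idempotents vary continuously.

By (4), (6) and Lemma 4.1, the span of $\mathsf e_0,\dots,\mathsf e_{2n},\eta$ is stable under $\operatorname{ad}A_{\mathbf a}$, and the matrix of this action is polynomial in $\mathbf a$. Its eigenvalues at $\mathbf a=0$ are simple. So $\xi_k$ extends to a continuous family of eigenvectors $\xi_k(\mathbf a)$ near $0$.

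At $q=0$, the eigenvalues of equivariant multiplication by $c_1$ are $M\sum_j\pm a_j$, where the $a_j$ are the torus parameters. These are generically distinct. The discriminant of $c_1\star$ is therefore a nonzero weighted homogeneous polynomial in $(\mathbf a,q)$, and so it remains nonzero at $q=\pm1$.

Thus, for $\mathbf a$ in a dense open set, $A_{\mathbf a}$ has simple spectrum on each of the one or two summands of $\mathbb H_{\mathbf a}$. Its eigenvectors within a summand are then multiples of primitive idempotents. The operator $\xi_k(\mathbf a)$ maps each summand into a single summand, and maps eigenvectors to eigenvectors or to zero. So the assertion holds for such $\mathbf a$. Now let $\mathbf a\to0$. ∎

## 6. Proofs of the main results

Fix $m\in\mathbb Z$. Put $J=\{m,\dots,m+M-1\}$ and $\theta_m=-\pi(m+M)/M$. For $I\subset J$, put $E_I=\Phi_I(\delta^{m/2})\in\mathcal D$, and define $u_I$ by the formula in Theorem B.

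**Proposition 6.1.** *As $z\to0$ on any ray with $|\arg z-\theta_m|<\pi/(2M)$, the vector $e^{u_I/z}\mathcal Z(E_I)$ tends to a nonzero multiple of a primitive idempotent of $\mathbb H$ with eigenvalue $u_I$. Each primitive idempotent occurs for exactly one $I\subset J$.*

*Proof.* By (12), the operators $\xi_k$ and $\xi_{k-M}$ for $k\in J$ generate a nondegenerate Clifford algebra on $2M$ generators. Since $\dim\mathbb H=2^M$, the space $\mathbb H$ is its irreducible module. So the common kernel of the $\xi_{k-M}$, $k\in J$, is a line $\mathbb Cw_\emptyset$, and the vectors
$$w_I=\xi_{k_1}\cdots\xi_{k_r}w_\emptyset$$
form a basis of $\mathbb H$.

The operator $A$ preserves this line; say $Aw_\emptyset=uw_\emptyset$. Then $Aw_I=(u+\sum_{k\in I}v_k)w_I$. By Lemma 4.1, $A$ is a sum of operators of nonzero degree, so its trace is zero. Hence $u=u_\emptyset$ and $Aw_I=u_Iw_I$.

On our ray, $|\arg z+\pi\kappa(k)/M|<\pi/2$ for every $k\in J$. So Lemma 5.2 applies to all these $k$, and $\operatorname{Re}(v_k/z)>0$. In particular $u_\emptyset$ is a simple eigenvalue, and $w_\emptyset$ is a multiple of a primitive idempotent. By Lemma 5.3, so is every $w_I$. Since the $w_I$ form a basis, each primitive idempotent occurs once.

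On the ray, $e^{-u_\emptyset/z}$ strictly dominates all the other $e^{-u_I/z}$. Apply (F3) with an admissible phase close to $\arg z$. It gives a nonzero linear functional $\ell$ on flat sections such that
$$e^{u_\emptyset/z}y\to\ell(y)\,w_\emptyset .$$
By (11) and Lemma 5.2,
$$e^{u_I/z}\mathcal Z(E_I)\to C_X^{-|I|}\,\ell\bigl(\mathcal Z(E_\emptyset)\bigr)\,w_I.$$
In particular, $\ell(\mathcal Z(E_I))=0$ for $I\ne\emptyset$. By Proposition 3.4 and Lemma 3.1, the $E_I$ generate $\mathcal D$, so the $\mathcal Z(E_I)$ span all flat sections. Since $\ell\neq0$, we conclude that $\ell(\mathcal Z(E_\emptyset))\ne0$. ∎

**Proof of Theorem B.** Part (1) was proved in §3. For part (2), take $m=-N$, so that $\theta_m=-\epsilon\pi/M$. In case (LG), keep the $2^n$ subsets with $|I|\equiv N\pmod 2$. These are exactly the subsets for which $E_I\in\mathcal D_0=D^b(X)$, and then $\mathcal Z(E_I)$ takes values in $H_0$. ∎

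**Proof of Theorem A.** The non-admissible phases form a discrete set. So we can choose a ray in Theorem B(2) of the form $\arg z=\phi+\pi/2$ with $\phi$ admissible. Now apply Lemma 2.1. ∎

**Proof of Corollary C.** Each factor satisfies the conjecture by [GGI], [HK] or Theorem A. For a product, $Y$, $\widehat\Gamma$ and the idempotents are the tensor products of those of the factors, and the eigenvalues add. Choose a phase that is admissible for the product; it is then admissible for each factor. The exterior products of the corresponding exceptional objects form a full exceptional collection satisfying the hypothesis of Lemma 2.1. ∎

**Remark (Conjecture O and Gamma conjecture I).** Proposition 6.1 also recovers the earlier results for these varieties.

Write an eigenvalue of $A$ on $\mathbb H$ as $u=\frac12\sum_{k\in K}v_k$, where $K$ selects one member of each pair $\pm v_k$. If $|u|$ is maximal, then $|u-v_k|\le|u|$ for all $k\in K$, so these $v_k$ lie in an open half-plane. Hence $K$ is one of the windows $J$ modulo $2M$, and
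$$u=T_0e^{i\theta_m},\qquad T_0=\frac{M\,4^{-\epsilon/(2M)}}{\sin(\pi/2M)}.$$
This eigenvalue is simple. In case (LG), it belongs to $H_0$ exactly when $m+M$ is even. The Fano index is $M$ in case (LG) and $2M$ in case (OG), so this is Conjecture O.

For $m=-M$, the object $E_J$ is a shift of $\mathcal O$ by (B2) and (B3). So $e^{T_0/z}\mathcal Z(\mathcal O)$ has a nonzero limit as $z\to0^+$, which is Gamma conjecture I.
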